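\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\usepackage{parskip}

\newtheorem{thm}{Theorem}
\newtheorem{lma}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Ch}{\mathcal{C}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Conf}{Conf}

\begin{document}

\title{\textbf{On the non-amenability of the homeomorphism group of the disc and of its conservative subgroups.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the group of homeomorphisms of the two-disc fixing the boundary is not amenable as a topological group. The same holds, in the $C^0$-topology, for the volume-preserving and Hamiltonian groups of every manifold of dimension at least two. Along the way we show that the homeomorphism group of a closed surface acts strongly proximally on maximal chains of continua, and that all dense subgroups of the above groups are $C^*$-simple.
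\end{abstract}

\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}

In 1998 V. Pestov \cite{Pestov} discovered that the group of homeomorphisms of the interval fixing both endpoints is extremely amenable: each of its continuous actions on a compact space has a fixed point. In particular it is amenable as a topological group, although it contains non-abelian free groups. It is natural to ask whether the group $\Homeo(\D^n,\partial)$ of homeomorphisms of the $n$-disc fixing the boundary, or its volume-preserving subgroup, is amenable for $n\geq 2$.

Before reviewing what is known, let us explain the difficulty. To disprove amenability one needs a continuous action on a compact space without an invariant probability measure. The obvious spaces, such as the disc, its powers and its space of closed subsets, all contain fixed points. Free subgroups prove nothing, as Pestov's theorem shows. Nor do quasimorphisms help for the full group, since the compactly supported homeomorphisms of $\R^n$ have trivial bounded cohomology by a theorem of S. Matsumoto and S. Morita \cite{MM}. In the conservative case there is even some evidence in favor of amenability. The volume-preserving homeomorphisms of a cube are weakly dense in the group of all its measure-preserving transformations (see \cite{AP}), and T. Giordano and V. Pestov \cite{GP} proved that the latter group is extremely amenable.

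A more useful compact space, consisting of maximal chains of closed sets, was introduced into this subject by V. Uspenskij \cite{Usp}. Y. Gutman \cite{Gutman} studied the subspace of chains of connected sets in a closed manifold. He proved that the homeomorphism group acts on it minimally in dimensions at least two, and strongly proximally in dimensions at least three. The non-amenability of $\Homeo(\D^n,\partial)$ for $n\geq 3$ can be extracted from his theorem. The same space was later used to show that many homeomorphism groups have non-metrizable universal minimal flows \cite{GTZ,BCV}.

To our knowledge, this left open the case of dimension two, both for amenability and for strong proximality, as well as the volume-preserving case in higher dimensions. In this paper we settle these cases by one elementary argument. We show that a small group, such as the compactly supported Hamiltonian diffeomorphisms of a ball, can already concentrate any probability measure on the chains growing from the boundary near any prescribed such chain.

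A volume-preserving map cannot magnify a small set, so we spread it out instead. We mark a large number of points on a member of a random chain, and average over the group to equidistribute them in the configuration space. Averaging over configuration spaces is familiar from the work of J.-M. Gambaudo and \'E. Ghys on surfaces \cite{GG}. Here only the invariant product measure is needed, and no braid invariants, so the argument works in all dimensions.

Our main application concerns discrete groups. A group is $C^*$-simple if its reduced $C^*$-algebra is simple. Building on the work of M. Kalantar and M. Kennedy \cite{KK,Kennedy}, A. Le Boudec and N. Matte Bon \cite{LBMB} proved that a countable group of homeomorphisms is $C^*$-simple if its elements supported in any given non-empty open set form a non-amenable subgroup. We obtain a criterion that involves only the \emph{closure} of the group. It therefore applies to groups of analytic or polynomial maps, which have no non-trivial elements of small support.

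\subsection{Preliminaries}

\subsubsection{Amenability and boundaries}

A topological group is \emph{amenable} if each of its continuous actions on a non-empty compact Hausdorff space preserves a Radon probability measure. Such an action is a \emph{boundary} if the weak-$*$ closure of the orbit of every probability measure contains every Dirac measure. Equivalently, the action is minimal and strongly proximal \cite{Glasner}. A boundary with more than one point has no invariant probability measure.

Let $M$ be a connected manifold without boundary. We write $M^+$ for $M$ itself if it is compact, and for its one-point compactification otherwise. The \emph{$C^0$-topology} on $\Homeo(M)$ is the compact-open topology. It coincides with the topology of uniform convergence on $M^+$ \cite{Arens}.

We shall use the following theorem of Kennedy \cite{Kennedy}. If a discrete group $\Gamma$ is not $C^*$-simple, then there are an amenable subgroup $A\subset\Gamma$ and a finite set $F\subset\Gamma\setminus\{1\}$ such that every conjugate of $A$ meets $F$.

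\subsubsection{Chains}

Let $(X,d)$ be a compact connected metric space. Denote by $\K(X)$ the space of its non-empty closed subsets with the Hausdorff metric, also written $d$. A \emph{chain} is a compact connected subset of $\K(X)$ that is linearly ordered by inclusion and contains both a singleton $\{x\}$ and $X$. We say that it \emph{starts} at $x$. These are the maximal chains of continua of \cite{Gutman}. The closed balls about a point of a closed Riemannian manifold are an example.

Let $\Ch(X)$ be the set of chains, with the Hausdorff metric $D$ induced from $\K(X)$, and let $\Ch_x(X)$ be the closed subset of those starting at $x$. The space $\Ch(X)$ is compact and non-empty, and $\Homeo(X)$ acts on it continuously. The elementary facts about chains that we use are collected in Appendix \ref{app}.

\subsection{Main results}

Let $X$ be a closed connected Riemannian manifold of dimension $n\geq 2$, and let $o\in X$. Fix a smooth positive density $\mu$ of finite total mass on $X\setminus\{o\}$. We call a family of smooth vector fields \emph{admissible} if it has the following properties.
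\begin{enumerate}
\item Each field has compact support in $X\setminus\{o\}$ and preserves $\mu$.
\item For each $x\neq o$ and each neighborhood of $x$, the fields supported in that neighborhood span $T_xX$.
\end{enumerate}
Let $G$ be the group generated by the flows of an admissible family. For an open set $W$, let $G(W)$ be the subgroup generated by the flows of those fields that are supported in $W$.

There are two basic examples. Take $X=S^n$, identify $X\setminus\{o\}$ with an open ball $U\subset\R^n$, and let $\mu$ be the Lebesgue measure. The fields
\begin{equation}\label{eq:fields}
\xi^{ij}_H=(\partial_jH)\,\partial_i-(\partial_iH)\,\partial_j,\qquad i\neq j,\quad H\in C_c^\infty(U),
\end{equation}
form an admissible family. If $n$ is even, so do the Hamiltonian fields of the functions in $C_c^\infty(U)$. We refer to the two resulting groups as the \emph{model groups} of $U$.

Everything rests on the following concentration statement.

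\begin{thm}\label{thm:conc}
Let $c\in\Ch_o(X)$, and let $\eps>0$ be smaller than the injectivity radius of $X$. Let $\nu$ be a Borel probability measure on the set of chains starting at distance at most $\eps/2$ from $o$. Then there is $g\in G$ such that
\[\nu\{C:\ D(gC,c)\leq 7\eps\}>1-\eps.\]
\end{thm}

The space $\Ch_o(X)$ has more than one point, since a homeomorphism fixing $o$ can take a ball about $o$ to a set that is not such a ball. Letting $\eps\to 0$ we therefore get

\begin{cor}\label{cor:boundary}
The action of $G$ on $\Ch_o(X)$ is a boundary, and it has no invariant probability measure.
\end{cor}

If no volume has to be preserved, the starting point can be concentrated too. This extends Gutman's theorem to surfaces.

\begin{cor}\label{cor:closed}
For every closed connected smooth manifold $X$ of dimension at least two, the action of $\Diff_0(X)$, and hence of $\Homeo(X)$, on $\Ch(X)$ is a boundary.
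\end{cor}

Now let $M$ be any connected manifold of dimension $n\geq2$ without boundary, and let $\Gamma\subset\Homeo(M)$ be a subgroup. A \emph{flexible ball} for $\Gamma$ is an open set $U\subset M$, identified with a Euclidean ball, such that the $C^0$-closure of $\Gamma$ contains one of the model groups of $U$.

\begin{cor}\label{cor:nonamenable}
If $\Gamma$ has a flexible ball, then it preserves no probability measure on $\Ch(M^+)$. Hence $\Gamma$ is not amenable in the $C^0$-topology, nor in any finer group topology. In particular, none of the following groups is amenable in dimension at least two:
\begin{enumerate}
\item $\Homeo(\D^n,\partial)$ and its volume-preserving subgroup;
\item the group of compactly supported diffeomorphisms of a connected manifold, and its subgroup preserving a given volume form;
\item the group $\Ham_c(M,\omega)$ of a connected symplectic manifold, and its $C^0$-closure.
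\end{enumerate}
\end{cor}

Applying the same obstruction in several disjoint balls at once, we obtain our result on discrete groups.

\begin{thm}\label{thm:simple}
If every non-empty open subset of $M$ contains a flexible ball for $\Gamma$, then $\Gamma$, viewed as a discrete group, is $C^*$-simple. In particular, this holds for every $C^0$-dense subgroup of each group listed in Corollary \ref{cor:nonamenable}.
\end{thm}

\begin{cor}\label{cor:poly}
For every $n\geq2$ and every subfield $k\subset\R$, the group of polynomial automorphisms of $k^n$ and its tame subgroup are $C^*$-simple. So is the group of real-analytic diffeomorphisms of a closed connected real-analytic manifold of dimension at least two.
\end{cor}

The last four statements are proved in Section \ref{sec:appl}.

\begin{rmk}
By Pestov's theorem, Corollary \ref{cor:nonamenable} fails for $\Homeo(\D^1,\partial)$. We do not identify the largest boundary of any of these groups. Our argument also says nothing about topologies that are not finer than the $C^0$-topology, such as the Hofer topology.
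\end{rmk}

\section{Proof.}\label{sec:proof}

We reduce Theorem \ref{thm:conc} to a topological lemma and an averaging lemma, which are proved in the next two sections.

By Lemma \ref{lma:chains} in the appendix, the chain $c$ has members
\[\{o\}=K_0\subset K_1\subset\dots\subset K_m=X,\qquad d(K_{j-1},K_j)\leq\eps,\]
and these are connected. Let $U_j$ be the open $\eps$-neighborhood of $K_j$. It is connected, and $U_0$ is the open ball of radius $\eps$ about $o$. Choose radii
\[\eps/2=r_0<r_1<\dots<r_m<\eps,\]
and let $B_j$ be the closed ball of radius $r_j$ about $o$. Our aim is to spread the part of a random chain that lies in $B_j$ over the set $U_j$.

For $1\leq j\leq m$ put
\[W_j=U_j\setminus B_{j-1},\qquad V_j=U_j\setminus\overline{U_{j-1}}\subset W_j.\]
The open set $W_j$ does not contain $o$, and it is connected. Indeed, a path in $U_j$ from a point of $W_j$ to $o$ meets the shell $U_0\setminus B_{j-1}$ before it meets $B_{j-1}$, and this shell is connected because $n\geq2$. Let $\Oo_j$ be a finite cover of $V_j$ by non-empty open subsets of $V_j$ of diameter less than $\eps$. If $V_j$ is empty, so is $\Oo_j$.

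Write $\Ch'$ for the compact set of chains starting in $B_0$. For $h\in G(W_j)$ set
\[E_j(h)=\{C\in\Ch':\ \text{there is } L\in C \text{ with } L\subset B_j \text{ and } hL\cap O\neq\emptyset \text{ for all } O\in\Oo_j\}.\]
This set is the projection of a relatively open subset of the compact space of pairs $(C,L)$ with $C\in\Ch'$, $L\in C$ and $L\subset B_j$. Hence it is $\sigma$-compact, and in particular Borel.

\begin{lma}\label{lma:top}
Let $g_j\in G(W_j)$ for $1\leq j\leq m$, and let $g=g_1\circ\dots\circ g_m$. Then $D(gC,c)\leq7\eps$ for every $C\in\bigcap_jE_j(g_j)$.
\end{lma}

It is thus enough to find, for each $j$, an element $g_j\in G(W_j)$ with
\begin{equation}\label{eq:goal}
\nu(E_j(g_j))>1-\eps/m.
\end{equation}
For this we pass to the space $\Conf_N(W)$ of ordered $N$-tuples of distinct points of $W$.

\begin{lma}\label{lma:avg}
Let $W\subset X\setminus\{o\}$ be non-empty, open and connected, let $\Oo$ be a finite family of non-empty open subsets of $W$, and let $\delta>0$. Then there is $N$ with the following property. For every compactly supported probability measure $\lambda$ on $\Conf_N(W)$ there is $h\in G(W)$ such that
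\[\lambda\{x:\ \text{each } O\in\Oo \text{ contains one of } h(x_1),\dots,h(x_N)\}>1-\delta.\]
\end{lma}

Fix $j$, and take $N$ from Lemma \ref{lma:avg} for $W_j$, $\Oo_j$ and $\delta=\eps/m$. Choose $r_{j-1}<s_1<\dots<s_N\leq r_j$, and consider the compact space
\[Z=\{(C,L,x)\in\Ch'\times\K(X)\times X^N:\ L\in C,\ L\subset B_j,\ x_i\in L \text{ and } d(x_i,o)=s_i \text{ for all } i\}.\]

The projection $Z\to\Ch'$ is onto. To see this, let $C\in\Ch'$. The function $L\mapsto\max_{y\in L}d(y,o)$ is continuous on the connected set $C$. It is at most $r_0$ on the singleton and at least $\eps$ on $X$, so it takes each of the values $s_i$. The largest of $N$ members realizing these values lies in $B_j$ and contains a point at each distance $s_i$ from $o$.

A probability measure lifts along any continuous surjection of compact metric spaces. Lift $\nu$ to $Z$, and let $\lambda$ be the image of the lift under $(C,L,x)\mapsto x$. The $s_i$ are distinct and lie in $(r_{j-1},\eps)$, so $\lambda$ has compact support in $\Conf_N(W_j)$. Let $g_j$ be the element provided by Lemma \ref{lma:avg}. If $(C,L,x)\in Z$ and each $O\in\Oo_j$ contains some $g_j(x_i)$, then $C\in E_j(g_j)$. This gives \eqref{eq:goal}, and Theorem \ref{thm:conc} follows.

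\section{Topological step}

Here we prove Lemma \ref{lma:top}. The order of the factors of $g$ is chosen so that none of them undoes the work of another.

Let $C\in\bigcap_jE_j(g_j)$, and let $L_0=\{p\}$ be its singleton. For $j\geq1$ let $L_j$ be the largest member of $C$ contained in $B_j$, which exists by Lemma \ref{lma:chains}. Then $L_0\subset L_1\subset\dots\subset L_m$, and $g_jL_j$ meets every set in $\Oo_j$. We claim that
\begin{equation}\label{eq:close}
d(gL_j,K_j)\leq2\eps\qquad(0\leq j\leq m).
\end{equation}

If $i>j$, then $g_i$ is the identity on $B_{i-1}\supset B_j$. In particular $g(p)=p$, which proves \eqref{eq:close} for $j=0$. For $j\geq1$ we get
\[gL_j=g_1\circ\dots\circ g_j(L_j).\]
The maps $g_1,\dots,g_j$ are supported in $U_j$, and $L_j\subset U_j$. Therefore $gL_j\subset U_j$, so every point of $gL_j$ is within $\eps$ of $K_j$.

For the other direction, note that $g_1,\dots,g_{j-1}$ are supported in $U_{j-1}$ and hence fix $V_j$ pointwise. Thus $gL_j$ still meets every set in $\Oo_j$. Since $gL_i\subset gL_j$ for $i\leq j$, every point of $V_1\cup\dots\cup V_j$ is within $\eps$ of $gL_j$. Every point of $U_0$ is within $2\eps$ of $p\in gL_j$. The inclusions $U_i\subset V_i\cup\overline{U_{i-1}}$ show by induction that $U_0\cup V_1\cup\dots\cup V_j$ is dense in $U_j$, which contains $K_j$. This proves \eqref{eq:close}.

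It remains to compare the other members of the two chains. A member of $c$ lies between some $K_{j-1}$ and $K_j$. It is then within $\eps$ of $K_j$, and so within $3\eps$ of $gL_j$. A member of $gC$ that contains $gL_m$ is within $2\eps$ of $K_m=X$. Any other member of $gC$ lies between some $gL_{j-1}$ and $gL_j$. These two sets are at distance at most $5\eps$ by \eqref{eq:close}, so that member is within $7\eps$ of $K_j$. The lemma follows.

\section{Averaging over configuration spaces}

We now prove Lemma \ref{lma:avg}. Put $Y=\Conf_N(W)$, and let $\sigma$ be the probability measure on $Y$ proportional to $\mu^{\otimes N}$. The diagonal action of $G(W)$ preserves $\sigma$. The manifold $Y$ is connected, since it is obtained from $W^N$ by removing finitely many closed submanifolds of codimension $n\geq 2$.

Each admissible field supported in $W$ induces a vector field on $Y$. These induced fields span every tangent space $T_xY$: apply the second condition of admissibility to disjoint neighborhoods of $x_1,\dots,x_N$ in $W$.

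\subsection{Smoothing the measure}

The measure $\lambda$ of Section \ref{sec:proof} is singular, so we first regularize it.

\begin{lma}\label{lma:smooth}
Let $\lambda$ be a compactly supported probability measure on $Y$. There is a smooth family $\Phi_t\in G(W)$, parametrized by a cube $Q$ with normalized Lebesgue measure $dt$, such that
\[\lambda'=\int_Q(\Phi_t)_*\lambda\,dt\]
is absolutely continuous with respect to $\sigma$.
\end{lma}

\begin{proof}
By compactness, finitely many of the induced fields span $T_xY$ at all points $x$ of the support of $\lambda$. Let $\phi^1,\dots,\phi^r$ be their flows, and put $\Phi_t=\phi^1_{t_1}\circ\dots\circ\phi^r_{t_r}$. For such $x$, the map $t\mapsto\Phi_t(x)$ is a submersion at $t=0$. By compactness again, it is a submersion on a cube $Q$ about $0$ that does not depend on $x$. Preimages of null sets under submersions are null. Fubini's theorem now shows that $\lambda'$ vanishes on every $\sigma$-null Borel set.
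\end{proof}

\subsection{Equidistribution}

Let $P\subset Y$ be the open set of tuples that have a point in each $O\in\Oo$. We have
\[\sigma(Y\setminus P)\leq\sum_{O\in\Oo}\Big(1-\frac{\mu(O)}{\mu(W)}\Big)^N.\]
Choose $N$ so that the right hand side is less than $\delta/2$. This choice does not involve $\lambda$.

Given $\lambda$, let $u\in L^1(\sigma)$ be the density of the measure $\lambda'$ from Lemma \ref{lma:smooth}. Choose a bounded probability density $v$ with $\|u-v\|_1<\delta/4$. We use the minimal norm argument of L. Alaoglu and G. Birkhoff \cite{AB}. The group $G(W)$ acts on $L^2(\sigma)$ by linear isometries, and the closed convex hull of the orbit of $v$ has a unique element $w$ of least norm. By uniqueness, $w$ is invariant.

It follows that the distributional derivative of $w$ along each induced field is zero. Near every point of $Y$ some of these fields form a frame, so $w$ is locally constant almost everywhere. Since $Y$ is connected and $\int w\,d\sigma=1$, we conclude that $w=1$.

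Hence there are finitely many $h_l\in G(W)$ and weights $a_l\geq0$ of sum $1$ such that $\sum_l a_l\,v\circ h_l^{-1}$ is within $\delta/4$ of $1$ in $L^2(\sigma)$, and therefore in $L^1(\sigma)$. Consequently
\[\Big\|\sum_la_l\,u\circ h_l^{-1}-1\Big\|_1<\delta/2.\]
Integrating over $P$ we obtain
\[\sum_la_l\int_Q\lambda\big((h_l\circ\Phi_t)^{-1}P\big)\,dt>\sigma(P)-\delta/2>1-\delta.\]
Thus $\lambda(h^{-1}P)>1-\delta$ for at least one $h=h_l\circ\Phi_t$. This completes the proof of Lemma \ref{lma:avg}.

\section{Non-amenability, $C^*$-simplicity and examples}\label{sec:appl}

\begin{proof}[Proof of Corollary \ref{cor:closed}]
Let $\nu$ be a probability measure on $\Ch(X)$, and let $\lambda$ be the distribution of the starting point. Let $c$ be a chain, starting at $o$, and let $\eps>0$ be small.

Take a Morse function whose only local minimum is $o$, and let $\psi_s$ be its negative gradient flow. The points that do not converge to $o$ form a finite union $\Sigma$ of stable manifolds of positive codimension, so $\Sigma$ is a null set. The proof of Lemma \ref{lma:smooth}, applied to all vector fields on $X$ itself, gives $\Phi\in\Diff_0(X)$ with $(\Phi_*\lambda)(\Sigma)=0$. For large $s$, the measure $(\psi_s\circ\Phi)_*\nu$ gives mass greater than $1-\eps$ to the chains starting within $\eps/2$ of $o$.

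The divergence-free fields with compact support in $X\setminus\{o\}$ form an admissible family. Indeed, in a chart where the Riemannian density is $\rho\,dx$, they include the fields $\rho^{-1}\xi^{ij}_H$. Apply Theorem \ref{thm:conc} to the normalized restriction of $(\psi_s\circ\Phi)_*\nu$ to the chains starting within $\eps/2$ of $o$. We obtain a translate of $\nu$ that gives mass greater than $(1-\eps)^2$ to the closed $7\eps$-ball about $c$. Now let $\eps\to0$.
\end{proof}

For the remaining results we restrict chains to an open set. If $U\subset M$ is homeomorphic to an open ball, collapsing its complement gives a continuous surjection $M^+\to U^+\cong S^n$. By Lemma \ref{lma:chains}, it induces a continuous map $\Ch(M^+)\to\Ch(U^+)$. We write $\nu_U$ for the image of a probability measure $\nu$ under this map. For every homeomorphism $f$ of $M$ we have
\begin{equation}\label{eq:natural}
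(f_*\nu)_{fU}=f_*(\nu_U),
\end{equation}
where the right hand side depends only on the restriction of $f$ to $U$. For a flexible ball $U$, we denote by $G(U)$ a model group contained in the closure $\overline\Gamma$.

\begin{lma}\label{lma:local}
Let $\nu$ be a probability measure on $\Ch(M^+)$. Every flexible ball contains a flexible ball $U$ such that $\nu_U$ is not $G(U)$-invariant.
\end{lma}

\begin{proof}
A smaller Euclidean ball inside a flexible ball is flexible. Take two disjoint ones. For at least one of them, call it $U$, the chains starting outside $U$ have positive measure. Then $\nu_U$ gives positive mass to the invariant set $\Ch_o(U^+)$, where $o$ is the point at infinity. If $\nu_U$ were invariant, its normalized restriction to this set would contradict Corollary \ref{cor:boundary}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:nonamenable}]
The stabilizer of a probability measure $\nu$ on $\Ch(M^+)$ is closed in $\Homeo(M)$. If it contained $\Gamma$, it would contain $G(U)$ for every flexible ball $U$. By \eqref{eq:natural}, this contradicts Lemma \ref{lma:local}.

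For the groups in the first item take $M$ to be the interior of the disc, noting that the topology of uniform convergence on $\D^n$ is finer than the $C^0$-topology of its interior. For the second and third items, flexible balls are given by charts in which the volume form, or the symplectic form, is standard. In all three cases every non-empty open set contains a flexible ball.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:simple}]
Suppose that $\Gamma$ is not $C^*$-simple, and let $A$ and $F$ be as in Kennedy's theorem. The amenable group $A$ preserves a probability measure $\nu$ on $\Ch(M^+)$. For $g\in\Gamma$ the measure $g_*\nu$ is preserved by $gAg^{-1}$, and hence by an element of $F$. Since $F$ is finite, being preserved by an element of $F$ is a closed condition. Therefore
\begin{equation}\label{eq:confined}
\text{for every } g\in\overline\Gamma, \text{ the measure } g_*\nu \text{ is preserved by some } f\in F.
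\end{equation}

As in \cite{LBMB}, we work in disjoint sets displaced by the elements of $F$. Each $f\in F$ moves infinitely many points. Choosing successively, we find points $x_f$ such that the $2|F|$ points $x_f$ and $f(x_f)$ are all distinct. By the hypothesis and Lemma \ref{lma:local}, we can then choose flexible balls $U_f$ near $x_f$ such that:
\begin{itemize}
\item the $2|F|$ sets $U_f$ and $fU_f$ are pairwise disjoint;
\item the $G(U_f)$-orbit of $\nu_{U_f}$ has at least two elements.
\end{itemize}
By the second property, for each $f$ there is $g_f\in G(U_f)$ with
\[f_*(g_f)_*\nu_{U_f}\neq\nu_{fU_f}.\]
Let $g\in\overline\Gamma$ be the product of the commuting maps $g_f$, and put $\nu'=g_*\nu$. The map $g$ agrees with $g_f$ on $U_f$ and with the identity on $fU_f$. Hence \eqref{eq:natural} gives
\[(f_*\nu')_{fU_f}=f_*(g_f)_*\nu_{U_f}\neq\nu_{fU_f}=\nu'_{fU_f}.\]
So no element of $F$ preserves $\nu'$, contrary to \eqref{eq:confined}.

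The last assertion of the theorem follows because the hypothesis depends only on $\overline\Gamma$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:poly}]
The analytic diffeomorphisms of a closed analytic manifold are dense in the smooth ones, by the Grauert--Morrey theorem (see \cite[Chapter 2]{Hirsch}). Thus Theorem \ref{thm:simple} applies to them.

The polynomial groups in question act faithfully on $\R^n$, and they contain all elementary maps
\[x\mapsto x+p(x_1,\dots,\widehat{x_i},\dots,x_n)\,e_i\]
with $p$ a polynomial over $\Q$. Let $\Gamma\subset\Homeo(\R^n)$ be any group containing these maps. We check that every Euclidean ball is flexible, by the standard approximation by shears (compare \cite{Andersen}).

The group $\overline\Gamma$ contains the elementary maps with real coefficients, and hence $\mathrm{SL}_n(\R)$. Fix $i\neq j$, and consider a polynomial
\begin{equation}\label{eq:power}
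H=q\cdot(ax_i+bx_j)^l,
\end{equation}
where $q$ is a polynomial in the other $n-2$ variables. Define $\xi^{ij}_H$ by the formula in \eqref{eq:fields}. This field is zero if $l=0$. For $l\geq1$ its flow is
\[x\mapsto x+t\,l\,q\,(ax_i+bx_j)^{l-1}(b\,e_i-a\,e_j).\]
This map is conjugate to an elementary map by an element of $\mathrm{SL}_2(\R)$ acting on $(x_i,x_j)$, so it belongs to $\overline\Gamma$. Powers of linear forms span the polynomials in two variables, so every polynomial on $\R^n$ is a sum of terms of the form \eqref{eq:power}.

Now let $H\in C_c^\infty(\R^n)$ and $t\in\R$, and let $B$ be any closed ball containing the support of $H$. Approximate $H$ in the $C^2$-norm on a larger ball by a polynomial $H'$. The time-$t$ map of $\xi^{ij}_{H'}$ is then defined on $B$, and is uniformly close there to the time-$t$ map of $\xi^{ij}_H$. By the Lie--Trotter product formula, it is in turn a uniform limit on $B$ of compositions of flows of the terms \eqref{eq:power}. Since $B$ can be arbitrarily large, the flow of $\xi^{ij}_H$ lies in $\overline\Gamma$. Theorem \ref{thm:simple} now applies.
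\end{proof}

\appendix
\section{Elementary properties of chains}\label{app}

\begin{lma}\label{lma:chains}
Let $X$ be a compact connected metric space.
\begin{enumerate}
\item The space $\Ch(X)$ is compact and non-empty, and $\Homeo(X)$ acts on it continuously.
\item A continuous surjection of $X$ onto a metric space $X'$ induces a continuous map $\Ch(X)\to\Ch(X')$.
\item Every member of a chain is connected.
\item If a chain starts in a closed set $B$, then it has a largest member contained in $B$.
\item For every $\eps>0$, a chain has members $K_0\subset\dots\subset K_m=X$ such that $K_0$ is a singleton and $d(K_{j-1},K_j)\leq\eps$ for all $j$.
\end{enumerate}
\end{lma}

\begin{proof}
(1), (2). The conditions defining a chain pass to Hausdorff limits, so $\Ch(X)$ is closed in the compact space $\K(\K(X))$. It is non-empty by the classical theorem that every point of a continuum is joined to the whole continuum by an arc in the hyperspace that is ordered by inclusion \cite[Chapter 1]{Nadler}. A continuous map induces maps of $\K(X)$ and $\K(\K(X))$ with the same modulus of continuity, and uniformly close maps induce uniformly close maps. A surjection preserves all the conditions defining a chain.

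(3). Suppose that a member of a chain $C$ is a disjoint union of non-empty closed sets $K'$ and $K''$, where $K'$ contains the starting point. Each member of $C$ is comparable with $K'\cup K''$, so it either lies in $K'$ or meets $K''$. These alternatives split $C$ into two disjoint non-empty closed sets, which is impossible.

(4). The members contained in $B$ form a non-empty compact set $C_B$. For $L\in C_B$, the closed sets $\{L'\in C_B: L'\supset L\}$ are non-empty and nested, so they have a common element.

(5). Since the chain is connected, there is a finite sequence of members leading from the singleton to $X$ in steps of length at most $\eps$. List its distinct terms in increasing order as $K_0,\dots,K_m$. For each $j$, some step of the original sequence goes from a set $L\subset K_{j-1}$ to a set $L'\supset K_j$. Then $d(K_{j-1},K_j)\leq d(L,L')\leq\eps$.
\end{proof}

\end{document}
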